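\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathbb T}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfc}{\mathsf c}
\newcommand{\dimH}{\dim_{\mathcal H}}

\title{Curved Kakeya sets under Bourgain's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper, we reduce the curved Kakeya problem for an arbitrary smooth phase function satisfying Bourgain's condition to the standard Kakeya problem in higher dimensions. The phase need not be translation-invariant, and its curves need not be diffeomorphic to lines. Combined with the Kakeya maximal estimate that follows from OpenAI's recent manuscript on local smoothing, this shows that the associated curved Kakeya sets in $\R^d$ have Hausdorff dimension $d$ for every $d\ge3$. The theorem of Wang and Zahl alone gives the lower bound $5/2$ in $\R^3$.

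We also obtain the sharp bound for the curved Kakeya maximal function when $p\le(2d+1)/3$, and we show that Nikodym sets on Finsler manifolds of scalar flag curvature have full dimension.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Kakeya sets and curved Kakeya sets}
We first fix notation for the standard Kakeya problem.

\begin{definition}
The \textbf{Kakeya maximal function} in $\R^n$ is
\[
K_\delta f(\omega)=\sup_T\delta^{1-n}\int_T|f|,\qquad\omega\in S^{n-1},
\]
where $T$ ranges over the $\delta$-neighborhoods of unit segments parallel to $\omega$. For $1\le p<\infty$, let $\kappa_n(p)$ be the infimum of all $\kappa\ge0$ such that
$\|K_\delta f\|_p^p\le C\delta^{-\kappa}\|f\|_p^p$ for all $f$ and all $0<\delta<1$.
\end{definition}

Every Kakeya set in $\R^n$ has Hausdorff dimension at least $n-\kappa_n(p)$. We shall use two recent results on these exponents.

\begin{theorem}\label{input}\leavevmode
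\begin{enumerate}
\item[(a)] \textup{(\cite{WZ})} $\kappa_3(p)\to0$ as $p\to\infty$.
\item[(b)] \textup{(\cite{OAI})} $\kappa_n(p)=0$ for all $n\ge2$ and $p\ge n$.
\end{enumerate}
\end{theorem}

Wang and Zahl \cite[Theorem 1.2]{WZ} proved that for each $\epsilon>0$ there is $K$ with the following property. For small $\delta$, subsets $S_T$ of density at least $\lambda$ in direction-separated $\delta$-tubes $T\subset\R^3$ satisfy $|\bigcup S_T|\ge\delta^\epsilon\lambda^K\sum|T|$. Interpolation with the $L^\infty$ bound gives (a). Part (b) is the Kakeya maximal conjecture. It is a well-known consequence \cite{Sog91,Tao99,BouB} of Sogge's local smoothing conjecture, which is proved in all dimensions in OpenAI's manuscript \cite{OAI} of October 2026; see \cite{Wang} for an exposition. Since that manuscript is very recent, we indicate which of our results rely on it.

Now let $d\ge3$, and let $\phi(\x;y)$ be a smooth function of $\x=(x,t)\in\R^{d-1}\times\R$ and $y\in\R^{d-1}$, defined on a product of open balls about the origin. Put $G_0=\bigwedge_j\partial_{y_j}\nabla_\x\phi$.

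\begin{definition}[\cite{BouA,GWZ}]
The phase $\phi$ is \emph{non-degenerate} if $\nabla_\x\nabla_y\phi$ has rank $d-1$ and $(G_0\cdot\nabla_\x)\nabla_y^2\phi$ is invertible. It satisfies \emph{Bourgain's condition} if, in addition,
\[
(G_0\cdot\nabla_\x)^2\nabla_y^2\phi=C(\x;y)\,(G_0\cdot\nabla_\x)\nabla_y^2\phi
\]
everywhere, for a scalar function $C$. A set $E\subset\R^d$ is a \emph{curved Kakeya set} associated with $\phi$ if for each $y$ it contains a nonempty level curve $\{\x:\nabla_y\phi(\x;y)=w\}$.
\end{definition}

For a general non-degenerate phase, curved Kakeya sets may have dimension as small as $\lceil\frac{d+1}2\rceil$; see \cite{BouA,Wis}. Guo, Wang and Zhang \cite{GWZ} conjectured that Bourgain's condition characterizes the phases that obey the estimates of the restriction conjecture. The geometric part of their conjecture was formulated in \cite{Nad25}.

\begin{conjecture}\label{conj}
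If $\phi$ satisfies Bourgain's condition, then every associated curved Kakeya set has Hausdorff dimension $d$.
\end{conjecture}

For general $\phi$, the best known lower bound has been $7/3$ in $\R^3$ and $(2-\sqrt2)d+O(1)$ in $\R^d$. It comes from the polynomial Wolff axiom of \cite{GWZ} and the method of Hickman, Rogers and Zhang \cite{HRZ}; see \cite{DGGZ,GGNSZ}.

More is known under additional hypotheses. Gao, Liu and Xi \cite{GLX} reduced the conjecture to the standard Kakeya problem when $\phi=\langle x,y\rangle+\psi(t;y)$ is translation-invariant, by straightening the curves. Nadjimzadah \cite{Nad25} reduced the sticky case to the standard sticky problem. He also found a phase, the tan-example, which satisfies Bourgain's condition but cannot be straightened. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ} showed that the incidence structure behind Wolff's hairbrush argument exists only for families that can be straightened. Most recently, Nadjimzadah \cite{Nad26} lifted the tan-example and certain polynomial families to lines in higher dimensions. He left open whether every family satisfying Bourgain's condition reduces to the standard problem.

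We show that it does. Using Theorem \ref{input}(b), this settles Conjecture \ref{conj}.

\begin{theorem}\label{main}
Let $d\ge3$, and let $\phi$ be any smooth phase satisfying Bourgain's condition. Then every curved Kakeya set associated with $\phi$ has Hausdorff dimension $d$.
\end{theorem}

The reduction is quantitative, and it applies to the more general families of curves introduced in \cite{GGNSZ}. Throughout the paper, $m=d-1\ge2$.

\begin{definition}\label{family}
Let $U\subset\R^m\times\R^m$ be open, let $I$ be an open interval, and write $z=(y,w)$. A smooth map $X:U\times I\to\R^m$ is a \emph{Bourgain family} if $\partial_wX$ is invertible and the matrix $\Lambda=-(\partial_wX)^{-1}\partial_yX$ satisfies
\begin{equation}\label{B}
\det\partial_t\Lambda\ne0,\qquad\partial_t^2\Lambda=\mu\,\partial_t\Lambda
\end{equation}
for a scalar function $\mu$. Its curves are $\gamma_z(t)=(X(z,t),t)$, and $y$ is the \emph{direction} of $\gamma_z$.
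\end{definition}

For a compact set $Z\subset U$ and a compact interval $J\subset I$, put
\[
T_z^\delta=\{(x,t):t\in J,\ |x-X(z,t)|\le\delta\},\qquad
\K_\delta f(y)=\sup_{w:\,(y,w)\in Z}\delta^{-m}\int_{T_{y,w}^\delta}|f|,
\]
where an empty supremum is $0$. Let $\kappa_X(p)$ be the infimum of all $\kappa\ge0$ such that $\|\K_\delta f\|_p^p\le C_{Z,J}\delta^{-\kappa}\|f\|_p^p$ for all $Z$, $J$, $f$ and $0<\delta<1$. The next theorem does not use Theorem \ref{input}.

\begin{theorem}\label{transfer}
Let $X$ be a Bourgain family in $\R^d$. For an integer $D\ge1$, put $N=(d-1)D+1$. Then for every $1\le p<\infty$,
\[
\kappa_X(p)\le\frac{d-1+\kappa_d(p)+(D+1)\kappa_N(p)}{D+3}.
\]
\end{theorem}

Theorem \ref{main} follows by letting $D\to\infty$. The case $D=1$ involves only the standard problem in $\R^d$. It yields the analogue of Wolff's bound \cite{Wolff}, which was listed as open in \cite{Nad25}, without any appeal to \cite{OAI}.

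\begin{corollary}\label{wolff}
Theorem \ref{input}(a) alone implies that, under Bourgain's condition, curved Kakeya sets in $\R^3$ have Hausdorff dimension at least $5/2$.
\end{corollary}

For the maximal function, Theorem \ref{input}(b) gives the following bounds.

\begin{theorem}\label{maximal}
Every Bourgain family in $\R^d$ satisfies
\begin{enumerate}
\item[(a)] $\kappa_X(p)\le\frac{d-1}{D+3}$ whenever $D\ge1$ is an integer and $p\ge(d-1)D+1$;
\item[(b)] $\kappa_X(p)=d-p$ for $1\le p\le\frac{2d+1}3$.
\end{enumerate}
\end{theorem}

For $d\ge5$, the range in (b) is larger than the one in \cite{DGGZ}; see Table \ref{table}. It is conjectured that (b) holds for all $p\le d$. We do not prove this; see Remark \ref{short}.

\begin{table}[h]
\centering
\caption{Bounds valid for every phase satisfying Bourgain's condition.}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
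\hline
$d$ & Dimension and sharp range & Dimension & Sharp range\\
 & of $p$ in \cite{DGGZ} & (Theorem \ref{main}) & (Theorem \ref{maximal})\\
\hline
$3$ & $7/3$ & $3$ & $7/3$\\
$4$ & $3$ & $4$ & $3$\\
$5$ & $18/5$ & $5$ & $11/3$\\
$d$ & $(2-\sqrt2)d+O(1)$ & $d$ & $(2d+1)/3$\\
\hline
\end{tabular}
\end{table}

The main new ingredient is a normal form. In suitable coordinates, the curves within distance $\rho$ of a given curve are polynomial graphs of degree $D$, up to an error $O(\rho^{D+2})$. Moreover, the leading coefficient is a diffeomorphic image of the direction. Such graphs can be lifted to lines by the construction of \cite{Nad26}. Restricting attention to $\rho$-tubes costs a power of $\rho$, and this cost is negligible when $D$ is large.

Our starting point, the integrated form \eqref{cB} of Bourgain's condition, is taken from \cite{Nad25}, where straightening with error $O(\rho^2)$ is proved. The polynomial dependence on the curve parameter in Lemma \ref{riccati} is a mechanism familiar from twistor theory and torsion-free path geometry \cite{Pen,Gro}. A coordinate-free description of Bourgain's condition is given in Tao's appendix to \cite{GGNSZ}.

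\subsection{Nikodym sets on manifolds}
Let $M^d$ be a complete Finsler manifold with injectivity radius at least $10$. For a Borel set $E\subset M^d$ and $0<\lambda<1$, let $E_\lambda^\star$ be the set of points lying on a unit geodesic segment $\gamma$ with $|\gamma\cap E|\ge\lambda$. We call $E$ a \textbf{Nikodym set} if $E_\lambda^\star$ has positive measure for some $\lambda$.

Minicozzi and Sogge \cite{MS} showed that Nikodym sets need not have full dimension, even for Riemannian metrics. For constant sectional curvature, Gao, Liu and Xi \cite{GLX} reduced the problem to the standard Kakeya problem by mapping geodesics to lines. Our method needs no such map. Recall that $M^d$ has \emph{scalar flag curvature} if, for each unit vector $V$, the Riemann curvature operator $R_V$ acts on $T_xM/\R V$ as a scalar. Theorem \ref{input}(b) gives the following.

\begin{theorem}\label{finsler}
Every Nikodym set on a Finsler manifold $M^d$ of scalar flag curvature, $d\ge3$, has Hausdorff dimension $d$.
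\end{theorem}

This class contains the Riemannian space forms. It also contains metrics whose geodesics cannot be straightened, such as those of Bao and Shen \cite{BS}.

\subsection{Organization}
Section \ref{sec normal} establishes the normal form. In Section \ref{sec max}, we use it to prove Theorem \ref{transfer}. Section \ref{sec app} contains the proofs of the remaining results. Implicit constants may depend on $X,Z,J,D,p$ and $\epsilon$, but never on the scales.

\section{A normal form under Bourgain's condition}\label{sec normal}

\subsection{From phase functions to Bourgain families}
The following observation appears in \cite{GGNSZ}.

\begin{lemma}\label{phase}
If $\phi$ satisfies Bourgain's condition, then its level curves locally form a Bourgain family with direction $y$.
\end{lemma}

\begin{proof}
After permuting the coordinates of $\x$, we may assume that $\nabla_x\nabla_y\phi$ is invertible near the given point. Define $X$ by $\nabla_y\phi(X,t;y)=w$. Differentiating this identity shows that $\partial_wX$ is invertible and that $\Lambda=\nabla_y^2\phi(X,t;y)$.

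For fixed $y$, the vector field $G_0\cdot\nabla_\x$ does not vanish and annihilates $\nabla_y\phi$. In the coordinates $(w,t)$ it therefore equals $g\partial_t$ with $g\ne0$. The hypotheses on $\phi$ say that $g\partial_t\Lambda$ is invertible and that $(g\partial_t)^2\Lambda=Cg\partial_t\Lambda$. This gives \eqref{B}.
\end{proof}

\subsection{A Riccati equation}\label{sub riccati}
Fix a Bourgain family $X$, a point $z_*=(y_*,w_*)\in U$ and a compact interval $J\subset I$. Choose $t_1\in I$ with $t_1<\min J$. We shrink neighborhoods of $z_*$ and of the arc $\gamma_{z_*}(J)$ finitely many times without further comment.

The function $\mu$ is smooth because $\partial_t\Lambda$ is invertible. Integrating \eqref{B} gives
\[
\Lambda(z,t)=\Lambda(z,t_1)+c(z,t)\,\partial_t\Lambda(z,t_1),
\]
where $c$ is a smooth scalar function with $c(z,t_1)=0$ and $\partial_tc>0$. At fixed $t$ we have $dX=\partial_wX\,(dw-\Lambda\,dy)$. Hence, if we use $X(y,w,t_1)$ as the new parameter $w$, then $\Lambda$ is replaced by $\partial_wX(z,t_1)(\Lambda(z,t)-\Lambda(z,t_1))$. This changes neither the curves nor their directions. We may thus assume that
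\begin{equation}\label{cB}
X(y,w,t_1)=w,\qquad\Lambda(z,t)=c(z,t)B(z),
\end{equation}
with $B$ invertible. Write $b=B^{-1}$.

For $t>t_1$, the matrix $\partial_yX=-c\,(\partial_wX)B$ is invertible. By the implicit function theorem and compactness, there is a neighborhood $\Omega\subset\{t>t_1\}$ of $\gamma_{z_*}(J)$ with the following property. For $\x=(x,t)\in\Omega$ and $w$ near $w_*$, the equation $X(y,w,t)=x$ has a unique solution $y=\sy(\x,w)$ near $y_*$, and this solution is smooth. It is the direction of the curve joining $(w,t_1)$ to $\x$. Put
\[
\sfc(\x,w)=c(\sy(\x,w),w,t),\qquad\sfs=1/\sfc .
\]
Both functions are comparable to $1$. Since $\partial_tc>0$, the map
\begin{equation}\label{polar}
\x\longmapsto(\sy(\x,w),\sfc(\x,w))
\end{equation}
is a diffeomorphism of $\Omega$ onto its image for each $w$. One may think of \eqref{polar} as polar coordinates centered at $(w,t_1)$. We now compute how they vary with the center.

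\begin{lemma}\label{riccati}
There are smooth $\R^m$-valued functions $\alpha(z)$ and $\beta(z)$ such that, for every $\x\in\Omega$,
\begin{equation}\label{system}
\partial_w\sy=\sfs\,b(\sy,w),\qquad
\nabla_w\sfs=\sfs\,\alpha(\sy,w)+\sfs^2\beta(\sy,w).
\end{equation}
\end{lemma}

\begin{proof}
With $\x$ fixed, $dX=0$ means $dw=cB\,dy$. This is the first equation.

Let $\partial_i$ denote the total derivative in $w_i$ with $\x$ fixed. The identity $\partial_i\partial_j\sy_k=\partial_j\partial_i\sy_k$ reads
\[
(\partial_i\sfs)b_{kj}-(\partial_j\sfs)b_{ki}=\sfs\,(\partial_jb_{ki}-\partial_ib_{kj}).
\]
Multiply by $B_{jk}$ and sum over $j$ and $k$ to obtain
\begin{equation}\label{trace}
(m-1)\,\partial_i\sfs=\sfs\sum_{j,k}B_{jk}(\partial_jb_{ki}-\partial_ib_{kj}).
\end{equation}
By the first equation and the chain rule,
\[
\partial_ib=\frac{\partial b}{\partial w_i}+\sfs\sum_lb_{li}\frac{\partial b}{\partial y_l}.
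\]
This is affine in $\sfs$, with coefficients that depend only on $(\sy,w)$. Since $m\ge2$, the second equation follows from \eqref{trace}.
\end{proof}

\subsection{Polynomial approximation}
The special form of \eqref{system} gives an exact description of the curves in the coordinates \eqref{polar}.

\begin{lemma}\label{exact}
There is a smooth $\R^m$-valued function $H(y,w_0,v,u)$, defined near $(y_*,w_*,0,0)$, such that
\begin{equation}\label{H0}
H(y,w_0,v,0)=y,\qquad\partial_uH(y,w_0,0,0)=-b(y,w_0),
\end{equation}
and the following holds. If $(y,w)$ is near $z_*$, $w_0$ is near $w_*$ and $v=w-w_0$, then
\begin{equation}\label{H}
\sy(\x,w_0)=H\Bigl(y,w_0,v,\frac{v}{\sfc(\x,w_0)}\Bigr)\qquad\text{for all }\x\in\gamma_{y,w}(J).
\end{equation}
\end{lemma}

\begin{proof}
Regard $(\eta,w_0,v,u)$ as independent parameters near $(y_*,w_*,0,0)$. For $0\le r\le1$, consider the initial value problem
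\begin{equation}\label{ode}
\begin{cases}
\xi'=q\,b(\xi,w_0+rv)\,u,&\xi(0)=\eta,\\
q'=q\,\alpha(\xi,w_0+rv)\cdot v+q^2\beta(\xi,w_0+rv)\cdot u,&q(0)=1.
\end{cases}
\end{equation}
When $v=u=0$, the solution is constant. Hence for small $v$ and $u$ it exists on $[0,1]$ and is smooth in the parameters. Put $\Phi(\eta,w_0,v,u)=\xi(1)$. Then
\[
\Phi(\eta,w_0,v,0)=\eta,\qquad\partial_u\Phi(\eta,w_0,0,0)=b(\eta,w_0).
\]
By the implicit function theorem, the equation $\Phi(\eta,w_0,v,u)=y$ has a locally unique smooth solution $\eta=H(y,w_0,v,u)$, and it satisfies \eqref{H0}.

Now let $\x\in\gamma_{y,w}(J)$. By Lemma \ref{riccati}, the functions
\[
\xi(r)=\sy(\x,w_0+rv),\qquad q(r)=\frac{\sfs(\x,w_0+rv)}{\sfs(\x,w_0)}
\]
solve \eqref{ode} with $\eta=\sy(\x,w_0)$ and $u=\sfs(\x,w_0)v$. Since $\xi(1)=\sy(\x,w)=y$, we obtain \eqref{H}.
\end{proof}

In \eqref{H}, the time variable $\sfc$ enters only through the small vector $v/\sfc$. A Taylor expansion in this vector therefore produces polynomials.

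\begin{prop}\label{normal}
Let $D\ge1$. There are closed cubes $Y$ and $W$ centered at $y_*$ and $w_*$, and an open set $\Omega$ containing $\gamma_z(J)$ for all $z\in Y\times W$, with the following property.

For each $z_0=(y_0,w_0)\in Y\times W$ there are diffeomorphisms $\Theta_{z_0}$ on $\Omega$ and $g_{z_0}$ on $Y$, with $g_{z_0}(y_0)=0$, whose differentials and inverse differentials are bounded uniformly in $z_0$. If $z=(y,w)\in Y\times W$ and $|z-z_0|\le\rho$, then
\[
\Theta_{z_0}(\gamma_z(J))\subset\bigl\{(x,\tau):|\tau|\le C,\ |x-P(\tau)|\le C\rho^{D+2}\bigr\}
\]
for a polynomial
\[
P(\tau)=g_{z_0}(y)\,\tau^D+\sum_{j=0}^{D-1}b_j\tau^j,\qquad b_j\in\R^m,\quad|b_j|\le C\rho .
\]
\end{prop}

\begin{proof}
By \eqref{H0}, the map $u\mapsto H(y_0,w_0,0,u)$ is a local diffeomorphism sending $0$ to $y_0$. Let $g_{z_0}$ be its inverse. For $z_0$ near $z_*$, it is defined on a fixed ball about $y_*$ and depends smoothly on $z_0$. Define
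\[
\Theta_{z_0}(\x)=\bigl(\sfc(\x,w_0)^D\,g_{z_0}(\sy(\x,w_0)),\ \sfc(\x,w_0)\bigr).
\]
Since \eqref{polar} is a diffeomorphism and $\sfc\sim1$, these maps have the required uniform bounds.

Put $F(y,v,u)=g_{z_0}(H(y,w_0,v,u))$. Then
\[
F(y,v,0)=g_{z_0}(y),\qquad F(y_0,0,u)=u .
\]
Because $D+1\ge2$, the second identity gives $\partial_u^{D+1}F(y_0,0,u)=0$. Hence $\partial_u^{D+1}F(y,v,u)=O(\rho)$ whenever $|y-y_0|,|v|\le\rho$. For $\tau\sim1$, Taylor's theorem now gives
\[
F(y,v,v/\tau)=g_{z_0}(y)+\sum_{j=1}^Da_j\tau^{-j}+O(\rho^{D+2}),
\]
where $a_j=\frac1{j!}\partial_u^jF(y,v,0)[v,\dots,v]=O(\rho)$.

By \eqref{H}, each point of $\Theta_{z_0}(\gamma_z(J))$ has the form $(\tau^DF(y,v,v/\tau),\tau)$ with $v=w-w_0$ and $\tau\sim1$. The proposition follows with $b_j=a_{D-j}$.
\end{proof}

\begin{remark}
For $D=1$, the curves are straightened with error $O(\rho^3)$. The tan-example of \cite{Nad25} shows that straightening with error $O(\rho^4)$ is impossible in general.
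\end{remark}

\section{The curved Kakeya maximal function}\label{sec max}

Fix $D$ and $p$, and let $N=mD+1$. For $e\in\R^{n-1}$, we write $K_\delta f(e)$ for the value of $K_\delta f$ in the direction of $(e,1)$. On bounded sets of slopes $e$, this change of variables has Jacobian comparable to $1$. We shall also use the fact that the $C\delta$-neighborhood of a segment of length $C$ is covered by $O(1)$ unit $\delta$-tubes with the same direction.

\subsection{Lifting polynomial curves}
For $R\ge1$ and $0<\eta\le1$, define
\[
\mathcal P_\eta h(a)=\sup_P\ \eta^{-m}\int_{|\tau|\le R}\int_{|x-P(\tau)|\le R\eta}|h(x,\tau)|\,dx\,d\tau ,
\]
where $P(\tau)=a\tau^D+\sum_{j<D}b_j\tau^j$ and the supremum is over $|b_j|\le R$. The next lemma is Nadjimzadah's lifting argument \cite{Nad26}. We give the short proof in the form that we need.

\begin{lemma}\label{lift}
For every $\epsilon>0$,
\[
\int_{|a|\le R}(\mathcal P_\eta h)^p\,da\lesssim_R\eta^{-\kappa_N(p)-\epsilon}\|h\|_p^p .
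\]
\end{lemma}

\begin{proof}
On a sufficiently large fixed ball in $\R^N=(\R^m)^D\times\R$, let
\[
\tilde h(x_0,\dots,x_{D-1},\tau)=h\Bigl(\sum_{j=0}^{D-1}\tau^jx_j,\ \tau\Bigr),
\]
and let $\tilde h=0$ elsewhere. The substitution $x_0\mapsto x=\sum\tau^jx_j$ has Jacobian $1$, so $\|\tilde h\|_p\lesssim\|h\|_p$.

Given $P$, choose any $r_1,\dots,r_{D-1}$ in the unit ball of $\R^m$, and put $r_0=0$ and $r_D=a$. The line
\[
x_j(\tau)=b_j-r_j+\tau r_{j+1},\qquad0\le j\le D-1,
\]
has slope $(r_1,\dots,r_{D-1},a)$, and $\sum\tau^jx_j(\tau)=P(\tau)$ by telescoping. Consequently, the region
\[
|\tau|\le R,\qquad|x-P(\tau)|\le R\eta,\qquad|x_j-x_j(\tau)|\le\eta\quad(1\le j\le D-1)
\]
lies within $O(\eta)$ of this line. Integrating $|\tilde h|$ over the region gives
\[
\mathcal P_\eta h(a)\lesssim K_\eta\tilde h(r_1,\dots,r_{D-1},a).
\]
Take $p$-th powers and integrate in $r_1,\dots,r_{D-1}$ and $a$.
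\end{proof}

\subsection{Directions in a small cube}
Let $Z=Y\times W$ be as in Proposition \ref{normal}. We take $Z$ so small that $w\mapsto X(y,w,t)$ is bi-Lipschitz on $W$, uniformly for $y\in Y$ and $t\in J$.

\begin{prop}\label{cap}
Let $\rho$ be sufficiently small, let $\theta\subset Y$ be a cube of side comparable to $\rho$, and suppose that $\rho^{D+2}\le\sigma\le\rho$. Then
\[
\int_\theta(\K_\sigma f)^p\,dy\lesssim(\sigma/\rho)^{-\kappa_N(p)-\epsilon}\|f\|_p^p .
\]
\end{prop}

\begin{proof}
Let $y_0$ be the center of $\theta$, and let $w_0$ range over a maximal $\rho$-separated subset of $W$. Let $\K^{w_0}_\sigma$ be the maximal function in which the supremum is restricted to $|w-w_0|\le\rho$. For $y\in\theta$, all the tubes involved lie in $T_{z_0}^{C\rho}\subset\Omega$, where $z_0=(y_0,w_0)$. Define
\[
h(x,\tau)=(f\mathbf 1_{T_{z_0}^{C\rho}})\bigl(\Theta_{z_0}^{-1}(\rho x,\tau)\bigr),
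\]
extended by zero. Then $\|h\|_p^p\lesssim\rho^{-m}\int_{T_{z_0}^{C\rho}}|f|^p$.

Since $\sigma\ge\rho^{D+2}$, Proposition \ref{normal} shows that $\Theta_{z_0}$ maps each of these tubes into a set
$\{|\tau|\le C,\ |x-P(\tau)|\le C\sigma\}$. The polynomial $P/\rho$ has bounded coefficients, and its leading coefficient is $g_{z_0}(y)/\rho$. Hence, for a fixed large $R$,
\[
\K_\sigma^{w_0}f(y)\lesssim\mathcal P_{\sigma/\rho}h\bigl(g_{z_0}(y)/\rho\bigr),\qquad y\in\theta .
\]
Substituting $a=g_{z_0}(y)/\rho$ and applying Lemma \ref{lift}, we get
\[
\int_\theta(\K_\sigma^{w_0}f)^p\,dy\lesssim(\sigma/\rho)^{-\kappa_N(p)-\epsilon}\int_{T_{z_0}^{C\rho}}|f|^p .
\]
Finally, $(\K_\sigma f)^p\le\sum_{w_0}(\K_\sigma^{w_0}f)^p$, and the tubes $T_{z_0}^{C\rho}$ have bounded overlap as $w_0$ varies. Summing in $w_0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{transfer}}\label{sub proof}
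Choose a compact interval $J'\subset I$ containing $J$ in its interior. By compactness of $Z$, we may assume that $Z=Y\times W$ is a small product of cubes, as in Proposition \ref{cap} for the interval $J'$. Let $\K'_\sigma$ be the maximal function formed with $J'$. We may also assume that $\delta$ is small. Put
\[
\rho=\delta^{1/(D+3)},\qquad\sigma=\rho^{D+2}=\delta/\rho .
\]
We pass from scale $\delta$ to scale $\sigma$ by using the standard Kakeya estimate inside cubes of side $\sigma$.

For $\x=(x,t)\in\Omega$ and $y\in Y$, let $\sw(\x,y)$ be the solution of $X(y,\sw,t)=x$. Then
\[
e(\x,y)=\partial_tX(y,\sw(\x,y),t)
\]
is the slope at $\x$ of the curve with direction $y$. From $\partial_y\sw=\Lambda$ and $\partial_yX=-(\partial_wX)\Lambda$ we find
\begin{equation}\label{slope}
\partial_ye=-(\partial_wX)\,\partial_t\Lambda ,
\end{equation}
which is invertible. After shrinking $\Omega$ and $Z$, the map $y\mapsto e(\x,y)$ is thus bi-Lipschitz on $Y$, uniformly in $\x$.

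Partition $Y$ into cubes $\theta$ of side comparable to $\rho$. Tile $\R^d$ by cubes $Q$ of side $\sigma$ with centers $\x_Q$, and keep only those that meet some $T_z^\delta$ with $z\in Z$. Put
\[
f_Q(\x)=(f\mathbf 1_Q)(\x_Q+\sigma\x),\qquad
a_{Q,\theta}=\inf_{y'\in\theta}K_\rho f_Q(e(\x_Q,y')),\qquad
f_\theta=\sum_Qa_{Q,\theta}\mathbf 1_Q .
\]

Let $y,y'\in\theta$, and suppose that $T_{y,w}^\delta$ meets $Q$. Near $Q$, the slope of $\gamma_{y,w}$ equals $e(\x_Q,y')+O(\rho)$, because $\sigma\le\rho$. So $T_{y,w}^\delta\cap Q$ lies in a straight tube with slope $e(\x_Q,y')$, length $O(\sigma)$ and radius $O(\rho\sigma)=O(\delta)$. As $y'$ is arbitrary, rescaling gives
\[
\int_{T_{y,w}^\delta\cap Q}|f|\lesssim\sigma\delta^ma_{Q,\theta}.
\]
Every such $Q$ is contained in the $C\sigma$-tube about $\gamma_{y,w}(J')$. Summing over $Q$, we obtain
\begin{equation}\label{pointwise}
\K_\delta f(y)\lesssim\K'_{C\sigma}f_\theta(y),\qquad y\in\theta .
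\end{equation}

On the other hand, the bi-Lipschitz property of $e(\x_Q,\cdot)$ gives
\[
\sum_\theta a_{Q,\theta}^p\lesssim\rho^{-m}\int_YK_\rho f_Q(e(\x_Q,y))^p\,dy
\lesssim\rho^{-m-\kappa_d(p)-\epsilon}\,\sigma^{-d}\int_Q|f|^p .
\]
Multiplying by $|Q|=\sigma^d$ and summing over $Q$ yields
\begin{equation}\label{sum}
\sum_\theta\|f_\theta\|_p^p\lesssim\rho^{-m-\kappa_d(p)-\epsilon}\|f\|_p^p .
\end{equation}
Since $\sigma/\rho=\rho^{D+1}$, Proposition \ref{cap}, \eqref{pointwise} and \eqref{sum} imply
\[
\|\K_\delta f\|_p^p\lesssim\rho^{-(D+1)\kappa_N(p)-m-\kappa_d(p)-(D+2)\epsilon}\|f\|_p^p .
\]
This proves Theorem \ref{transfer}.\qed

\begin{remark}\label{uniform}
Suppose that $X$ depends smoothly on an auxiliary parameter in a compact set and is a Bourgain family for each value of the parameter. The functions constructed above then depend smoothly on the parameter as well. By compactness, the final estimate holds with a uniform constant.
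\end{remark}

\section{Applications}\label{sec app}

\subsection{Curved Kakeya sets}
We record the usual passage from maximal estimates to dimension. Below, $|\cdot|^*$ denotes Lebesgue outer measure.

\begin{prop}\label{dimension}
Let $X$ be a Bourgain family and let $E\subset\R^d$. Let $A$ be the set of directions $y$ such that $|\{t:\gamma_{y,w}(t)\in E\}|^*>0$ for some $w$. If $|A|^*>0$, then
\[
\dimH E\ge d-\kappa_X(p)\qquad\text{for all }1\le p<\infty .
\]
In particular, Theorem \ref{input}(b) implies that $\dimH E=d$.
\end{prop}

\begin{proof}
By countable subadditivity, there are $Z$, $J$, $\lambda>0$ and a set $A'$ with $|A'|^*>0$ such that each $y\in A'$ has a $w$ with $(y,w)\in Z$ and $|\{t\in J:\gamma_{y,w}(t)\in E\}|^*\ge\lambda$.

Cover $E$ by dyadic cubes of side at most $1/2$. Suppose that $n_k$ of them have side $2^{-k}$, and let $E_k$ be the $2^{-k}$-neighborhood of their union. For each $y\in A'$ there is a $k$ with $\K_{2^{-k}}\mathbf 1_{E_k}(y)\gtrsim\lambda k^{-2}$. By Chebyshev's inequality,
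\[
|A'|^*\lesssim_\lambda\sum_kk^{2p}\,2^{k(\kappa_X(p)+\epsilon)}n_k2^{-kd}
\lesssim\sum_kn_k2^{-k(d-\kappa_X(p)-2\epsilon)} .
\]
This proves the first assertion.

For the second, take $p=mD+1$. Theorems \ref{input}(b) and \ref{transfer} give $\kappa_X(p)\le m/(D+3)$, and $D$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{wolff}]
By Lemma \ref{phase}, countably many Bourgain families cover the level curves of $\phi$. A curved Kakeya set contains an arc in each direction, so it satisfies the hypothesis of Proposition \ref{dimension} for one of these families. This proves Theorem \ref{main}.

For $d=3$ and $D=1$, Theorem \ref{transfer} reads $\kappa_X(p)\le\frac12+\frac34\kappa_3(p)$. Letting $p\to\infty$ and using Theorem \ref{input}(a) proves the corollary.
\end{proof}

The same proof shows that Theorem \ref{main} needs only a weak form of Theorem \ref{input}(b), namely that $\kappa_n(p)\to0$ as $p\to\infty$ for each $n$.

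\subsection{Proof of Theorem \ref{maximal}}
Part (a) follows at once from Theorems \ref{input}(b) and \ref{transfer}. In part (b), the lower bound follows by testing on a ball of radius $\delta$. For the upper bound, we combine (a) with Wolff's two-ends reduction \cite{Wolff} and Bourgain's bush argument \cite{BouB}.

Put $p=(2d+1)/3$, so that $d-p=m/3$. Localize $Z$ as in Section \ref{sub proof}. Let $\T$ be a set of tubes $T_z^\delta$, $z\in Z$, with $\delta$-separated directions, and suppose that $|E\cap T|\ge\lambda\delta^m$ for all $T\in\T$. We shall prove that
\begin{equation}\label{weak}
|E|\gtrsim\delta^{C\epsilon}\lambda^p\delta^{d-p}\,\delta^m\#\T .
\end{equation}
This is a restricted weak type $(p,p)$ estimate. Interpolating it with the trivial $L^1$ and $L^\infty$ bounds gives (b).

\emph{Step 1: the two-ends reduction.}
Fix a small dyadic number $r_0$. For each $T$, choose a dyadic interval $J_T$ of length $r\in[\delta,r_0]$ that maximizes $r^{-\epsilon}|E\cap T\cap\{t\in J_T\}|$. Put $S_T=E\cap T\cap\{t\in J_T\}$, so that $|S_T|\gtrsim\delta^\epsilon\lambda\delta^m$. By maximality, there is $c_\epsilon>0$ such that, if $c_\epsilon r\ge\delta$, then
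\begin{equation}\label{ends}
|S_T\cap\{|t-t'|\le c_\epsilon r\}|\le\tfrac12|S_T|\qquad\text{for every }t' .
\end{equation}
At the cost of a factor $\log(1/\delta)$ in $\#\T$, we may assume that $r$ is the same for all $T$.

Assign each $T$ to a dyadic cube $Q$ of side $r$ that meets $S_T$, so that $S_T\subset CQ$. Let $\T_Q$ be the set of tubes assigned to $Q$. Put
\[
\delta'=\delta/r,\qquad\lambda'=\delta^\epsilon\lambda/r .
\]
Choose $n\gtrsim r^m\#\T_Q$ tubes of $\T_Q$ with $\delta'$-separated directions. Dilate by $1/r$ about the center $\x_0=(x_0,t_0)$ of $Q$, and let $E'$ be the union of the corresponding dilated sets $S_T$. Each of these sets has measure $\gtrsim\lambda'\delta'^m$.

\emph{Step 2: the $L^d$ estimate.}
The dilated curves belong to the family
\[
\widetilde X(y,w,t)=r^{-1}\bigl[X\bigl(y,\sw((x_0+rw,t_0),y),t_0+rt\bigr)-x_0\bigr],\qquad|w|,|t|\le C .
\]
It depends smoothly on $(r,\x_0)$ down to $r=0$, where it equals $w+t\,e(\x_0,y)$. For $r>0$ it is a Bourgain family, since dilation and reparametrization in $w$ preserve Definition \ref{family}. For $r=0$ it is a Bourgain family by \eqref{slope}. Part (a) with $D=1$ and Remark \ref{uniform} therefore give
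\begin{equation}\label{first}
|E'|\gtrsim\lambda'^d\,\delta'^{m/4+\epsilon}\,\delta'^mn .
\end{equation}

\emph{Step 3: the bush estimate.}
By \eqref{slope}, the map $z\mapsto(X,\partial_tX)(z,t)$ has invertible differential. If $Z$ and $r_0$ are small, it follows that
\[
z\longmapsto\Bigl(X(z,t),\ \frac{X(z,t')-X(z,t)}{t'-t}\Bigr)
\]
is bi-Lipschitz, uniformly for $0<|t-t'|\le r_0$. Hence two $\delta$-tubes that meet at both heights $t$ and $t'$ have directions within $O(\delta/|t-t'|)$ of each other.

Some point belongs to $k\gtrsim\lambda'\delta'^mn/|E'|$ of the dilated sets. By the preceding observation, the parts of these $k$ sets at vertical distance more than $c_\epsilon$ from that point have bounded overlap. Thus \eqref{ends} gives $|E'|\gtrsim k\lambda'\delta'^m$. If $c_\epsilon r<\delta$, the same bound is trivial, because then $n\lesssim1$. Since $\delta'^mn\lesssim1$, we conclude that
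\begin{equation}\label{second}
|E'|\gtrsim\lambda'\delta'^mn^{1/2}\gtrsim\lambda'\,\delta'^{m/2}\,\delta'^mn .
\end{equation}

\emph{Step 4: conclusion.}
The geometric mean of \eqref{first} and \eqref{second}, with weights $2/3$ and $1/3$, gives
\[
|E'|\gtrsim\lambda'^p\,\delta'^{d-p+\epsilon}\,\delta'^mn .
\]
Undoing the dilation, we find
\[
|E\cap CQ|\ge r^d|E'|\gtrsim\delta^{(p+1)\epsilon}\lambda^p\delta^{d-p}\,\delta^m\#\T_Q .
\]
Summing over $Q$ proves \eqref{weak}.\qed

\subsection{Proof of Theorem \ref{finsler}}
Consider the unit vectors $V$ whose geodesic $\gamma_V([-1,1])$ meets $E$ in positive length. They form a Borel set whose projection to $M^d$ contains $E_\lambda^\star$. Hence there is a unit vector $V_0$ such that the part of this set in any neighborhood of $V_0$ projects onto a set of positive measure. This projection is analytic, and therefore measurable.

Choose coordinates $(x,t)$ near $\gamma_{V_0}([-2,2])$ in which this geodesic is the $t$-axis. By Fubini's theorem, the projection meets some slice $\{t=t_0\}$ in a set of positive $m$-dimensional measure. Write the nearby geodesics as graphs $x=X(y,w,t)$, where $y$ is the position and $w$ is the slope at $t=t_0$. By Proposition \ref{dimension}, it suffices to show that $X$ is a Bourgain family on each side of $t_0$.

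Fix one of these geodesics $\gamma$, and let $s$ be arclength measured from $t=t_0$. Modulo $\dot\gamma$, the variation $dX$ is a Jacobi field. In a parallel frame of $TM/\R\dot\gamma$, scalar flag curvature reduces the Jacobi equation \cite{BCS} to the scalar equation $u''+K(s)u=0$. Let $u_1,u_2$ be its solutions with
\[
u_1(0)=u_2'(0)=1,\qquad u_1'(0)=u_2(0)=0 .
\]
Then
\[
dX=L(s)\bigl[u_1(s)\,dy+u_2(s)(C_1\,dy+C_2\,dw)\bigr],
\]
where the matrices $C_1$ and $C_2$ do not depend on $s$, and $L(s)$ and $C_2$ are invertible.

There are no conjugate points in this range, so $u_2(s)\ne0$ for $s\ne0$. Thus $\partial_wX$ is invertible for $t\ne t_0$, and
\[
\Lambda=-C_2^{-1}C_1-\frac{u_1}{u_2}\,C_2^{-1}.
\]
Since $(u_1/u_2)'=-u_2^{-2}\ne0$, condition \eqref{B} holds.\qed

\begin{remark}\label{short}
The estimate $\kappa_X(d)=0$ remains open, and we obtain no new bound for the oscillatory integral operators of \cite{GWZ}. The loss comes from Lemma \ref{lift}. Testing on $\{|x|\le\eta,\ |\tau|\le\eta^{1/D}\}$ shows that $\mathcal P_\eta$ must lose a power of $\eta$ when $p<mD+1$, because general polynomial curves can be tangent to one another. Distinct curves of a Bourgain family are never tangent, but the lift does not retain this information.
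\end{remark}

\end{document}
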